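\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amsmath, amssymb, amsthm, mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage[nameinlink, capitalise]{cleveref}
\usepackage{tikz-cd}

\swapnumbers
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}

\crefname{thm}{Theorem}{Theorems}
\crefname{lem}{Lemma}{Lemmas}
\crefname{prop}{Proposition}{Propositions}
\crefname{cor}{Corollary}{Corollaries}
\crefname{rem}{Remark}{Remarks}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
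\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Perf}{Perf}

\newcommand{\Funex}{\Fun^{\mathrm{ex}}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\catperf}{\mathrm{Cat}^{\mathrm{perf}}_\infty}
\newcommand{\mloc}{\mathcal{M}_{\mathrm{loc}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\op}{\mathrm{op}}

\title[A Kirchberg--Phillips theorem for stable $\infty$--categories]{A Kirchberg--Phillips theorem\\ for stable $\infty$--categories}
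\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every stable $\infty$--category has the same localizing motive as one in which $K$--theory classifies objects, and bivariant $K$--theory classifies exact functors, up to isomorphism.
For such a target, functor categories compute internal mapping objects of motives, and their $K$--theory is given by the plus construction.
As an application, we prove an analog of the Kirchberg--Phillips classification theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Grayson \cite{Gra12} presented the higher $K$--groups of an exact category by generators and relations.
Kasprowski and Winges \cite{KW19} extended his construction to stable $\infty$--categories and deduced that $K$--theory preserves products.
Ramzi, Sosnilo and Winges \cite{RSW25} then used the same construction to show that the universal localizing invariant $\cU \colon \catperf \to \mloc$ of Blumberg--Gepner--Tabuada \cite{BGT13} is a Dwyer--Kan localization, so that bivariant $K$--theory classes are equivalence classes of zig-zags of functors.
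The purpose of this article is to remove the relations from such descriptions.
After replacing the target by a category with the same motive, each class has a preferred representative, which is a single functor and is unique up to isomorphism.

The model for this comes from operator algebras.
The non-zero projections in a purely infinite simple $C^*$--algebra are classified by $K_0$ \cite{Cun81}.
For separable nuclear algebras of this kind, Kirchberg and Phillips \cite{Kir94,Phi00} proved that $KK$--theory classifies embeddings, and as a consequence the algebras themselves.

The role of embeddings will be played by \emph{separable} functors.
These are the exact functors $f \colon \cA \to \cB$ for which $\map_\cA(-,-) \to \map_\cB(f-,f-)$ has a natural retraction.
Fully faithful functors are separable, and so is any functor which has a separable direct summand.
A functor is a \emph{motivic equivalence} if $\cU$ inverts it.
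In \cref{sec:separable}, we prove the following stable uniqueness theorem.

\begin{thm}\label{thm:uniqueness}
Let $f,g \colon \cA \to \cB$ be separable functors in $\catperf$.
Then $\cU f \simeq \cU g$ if and only if there is a separable motivic equivalence $h \colon \cB \to \cB'$ such that $hf \simeq hg$.
\end{thm}

Let $\kappa$ be an uncountable regular cardinal.
We call $\cC \in \catperf$ \emph{$\kappa$--purely infinite} if for every $\kappa$--small $\cA \in \catperf$ the map
\[ \{\text{separable functors } \cA \to \cC\}/{\simeq} \;\longrightarrow\; \pi_0\Map_{\mloc}(\cU\cA,\cU\cC) \]
is a bijection.
For $\cA = \Sp^\omega$, this says that $K_0(\cC)$ is the set of isomorphism classes of those objects $X$ whose unit $\bbS \to \map(X,X)$ splits.
Every higher and lower $K$--group of $\cC$ is likewise a set of isomorphism classes of diagrams of a fixed shape, see \cref{cor:k-groups}.
Our main result, proved in \cref{sec:hull}, is that this property puts no restriction on the motive.

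\begin{thm}\label{thm:hull}
For every $\cC \in \catperf$ and every uncountable regular cardinal $\kappa$, there is a separable motivic equivalence $\cC \to \widehat{\cC}$ such that $\widehat{\cC}$ is $\kappa$--purely infinite.
\end{thm}

The definition only mentions $\pi_0$, but it determines mapping spaces, mapping spectra and internal mapping objects as well.
This is the subject of \cref{sec:functors}.

\begin{thm}\label{thm:functors}
Let $\cC$ be $\kappa$--purely infinite, let $\cA$ be $\kappa$--small, and put $\cF := \Funex(\cA,\cC)$.
\begin{enumerate}
 \item\label{it:internal-hom} Evaluation induces an equivalence $\cU\cF \simeq \uHom(\cU\cA,\cU\cC)$. In particular, $\bfK(\cF) \simeq \map(\cU\cA,\cU\cC)$.
 \item\label{it:plus} The map $\cF^\simeq \to \Map(\cU\cA,\cU\cC)$ is a group completion with respect to direct sum.
 If $R$ is the endomorphism ring spectrum of any separable functor $\cA \to \cC$, then $\cF \simeq \Perf(R)$, every perfect $R$--module is a summand of $R$, and
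 \[ \Map(\cU\cA,\cU\cC) \simeq K_0(\cF) \times BGL(R)^+. \]
\end{enumerate}
\end{thm}

Thus Quillen's plus construction computes every mapping space in $\mloc$.
The closest earlier results are due to Efimov \cite{Efi25}, who also extended the product theorem of \cite{KW19} to $\cU$.
For countable $\cA$, he identifies $\map(\cU\cA,\cU\cC)$ with $\Omega^2\bfK$ of the category of functors from $\cA$ to a twofold Calkin category of $\cC$.
He also realizes $\uHom$ by internal mapping objects of dualizable categories when the source is countable and either the source is proper or the target is a Calkin category.
\cref{thm:hull,thm:functors} apply to sources of any size, use ordinary functor categories, and identify the equivalence relation on representatives as isomorphism.
On the other hand, our replacement $\widehat{\cC}$ is not explicit.

A \emph{$\kappa$--Kirchberg category} is a $\kappa$--purely infinite category which is the colimit of a continuous chain, of length $\kappa$, of $\kappa$--small categories and separable functors.
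In \cref{sec:classification}, we characterize these by an extension property and classify them.

\begin{thm}\label{thm:classification}
Let $\kappa$ be an uncountable regular cardinal.
\begin{enumerate}
 \item\label{it:class-unique} If $\cC$ and $\cD$ are $\kappa$--Kirchberg categories, then every equivalence $\cU\cC \simeq \cU\cD$ is induced by an equivalence $\cC \simeq \cD$.
 \item\label{it:class-exist} If $\kappa^{<\kappa} = \kappa$, then $\cU$ induces a bijection between the equivalence classes of $\kappa$--Kirchberg categories and those of $\kappa^+$--compact motives.
\end{enumerate}
\end{thm}

The hypothesis in \eqref{it:class-exist} holds for every inaccessible cardinal, and for $\aleph_1$ under the continuum hypothesis.
No other result of this article needs such an assumption.
In contrast to the situation for $C^*$--algebras, the categories classified here are necessarily uncountable, see \cref{rem:uncountable}.

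The key step is \cref{prop:hnn}.
It is modeled on Waldhausen's splitting theorem for the $K$--theory of HNN extensions along pure embeddings \cite{Wal78}, and on the stable uniqueness theorems of operator $K$--theory \cite{DE02}.
Our proof replaces the analysis of Nil terms by Pe{\l}czy\'nski's decomposition method \cite{Pel60}.
The transfinite constructions follow the pattern of J\'onsson's homogeneous models \cite{Jon60} and of Elliott's intertwining argument.

\section{Localizing motives}\label{sec:motives}

This section fixes notation, states the results we quote from \cite{BGT13} and \cite{RSW25}, and adds some control on cardinalities.

\subsection{The universal localizing invariant}
Let $\catperf$ be the $\infty$--category of small idempotent complete stable $\infty$--categories and exact functors.
We refer to its objects and morphisms simply as \emph{categories} and \emph{functors}.
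It is compactly generated and closed symmetric monoidal, with unit $\Sp^\omega$ and internal mapping objects $\Funex(-,-)$.
We write $\Map$ for mapping spaces, $\map$ for mapping spectra, and $[-,-]$ for $\pi_0\Map$.

The functor $\cU \colon \catperf \to \mloc$ is the universal functor to a presentable stable $\infty$--category which preserves filtered colimits and sends exact sequences to cofiber sequences \cite[Theorem~8.7]{BGT13}.
It is symmetric monoidal \cite[Theorem~1.5]{RSW25}.
The tensor product of $\mloc$ preserves colimits in each variable, and we denote its unit by $\unit$ and its internal mapping objects by $\uHom$.
Non-connective $K$--theory is given by $\bfK(\cC) \simeq \map(\unit,\cU\cC)$ \cite[Theorem~9.8]{BGT13}.

By additivity, a cofiber sequence of functors $f' \to f \to f''$ gives $\cU f \simeq \cU f' + \cU f''$.
Hence there is a homomorphism
\begin{equation}\label{eq:comparison}
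 K_0(\Funex(\cA,\cC)) \to [\cU\cA,\cU\cC],
\end{equation}
and $\cU\cC \simeq 0$ whenever $\cC$ has countable coproducts.

\begin{thm}[{\cite[Theorem~1.5 and Section~2]{RSW25}}]\label{thm:rsw}
The functor $\cU$ is the Dwyer--Kan localization of $\catperf$ at the motivic equivalences.
These are the weak equivalences of a category of cofibrant objects whose cofibrations are the fully faithful functors.
In particular:
\begin{enumerate}
 \item fully faithful functors are stable under pushouts;
 \item every functor is a fully faithful functor followed by a motivic equivalence;
 \item every motive has the form $\cU\cD$, and every map $\cU\cB \to \cU\cD$ is represented by a zig-zag $\cB \to \cD' \leftarrow \cD$ whose second leg is a motivic equivalence.
\end{enumerate}
\end{thm}

Factoring the first leg of such a zig-zag gives the form in which we will use this.

\begin{cor}\label{cor:realize}
For every map $u \colon \cU\cB \to M$ in $\mloc$, there are a fully faithful functor $i \colon \cB \to \cB'$ and an equivalence $u' \colon \cU\cB' \to M$ with $u' \circ \cU i \simeq u$. \qed
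\end{cor}

\subsection{Small categories}
From now on, $\kappa$ and $\lambda$ are uncountable regular cardinals.
A category is \emph{$\kappa$--small} if it is $\kappa$--compact in $\catperf$.
Equivalently, it has fewer than $\kappa$ isomorphism classes of objects and the homotopy groups of its mapping spaces have fewer than $\kappa$ elements \cite[Section~3]{RSW25}.
The $\kappa$--small categories are closed under $\kappa$--small colimits and under tensor products, and every category is a $\kappa$--filtered colimit of $\kappa$--small ones.
The following lemma is well known.

\begin{lem}\label{lem:compact}
The motive of a $\kappa$--small category is $\kappa$--compact.
The motives of compact categories generate $\mloc$ under colimits and shifts.
\end{lem}
\begin{proof}
Let $\cP$ be the $\infty$--category of spectrum-valued presheaves on the compact objects of $\catperf$, and let $\psi \colon \catperf \to \cP$ extend the stable Yoneda functor by filtered colimits.
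A $\kappa$--small category is a retract of a $\kappa$--small filtered colimit of compact ones, so $\psi$ sends it to a $\kappa$--compact object.
By its universal property, $\mloc$ is the localization of $\cP$ which kills $\psi(0)$ and the total cofibers of the squares obtained from exact sequences.
This proves the second assertion.

Every exact sequence $\cA \to \cB \to \cB/\cA$ is a filtered colimit of exact sequences of $\aleph_1$--small categories: write $\cB = \colim_i \cB_i$ with $\cB_i$ compact, and let $\cA_i \subseteq \cB_i$ be the preimage of $\cA$.
So the kernel of the localization is generated by $\aleph_1$--compact objects of $\cP$.
Hence the local objects are closed under $\kappa$--filtered colimits, and the localization preserves $\kappa$--compact objects.
\end{proof}

\begin{lem}\label{lem:shrink}
Suppose that $\cU\cB$ is $\kappa$--compact.
Then every functor from a $\kappa$--small category to $\cB$ factors through a motivic equivalence $\cB_\infty \to \cB$ with $\cB_\infty$ $\kappa$--small.
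\end{lem}
\begin{proof}
We construct a sequence $\cB_0 \to \cB_1 \to \dots$ of $\kappa$--small categories over $\cB$.
Since $\cB$ is the $\kappa$--filtered colimit of the $\kappa$--small categories over it, we can choose $\cB_0$ such that the given functor factors through $\cB_0$ and $\cU\cB_0 \to \cU\cB$ has a section.
Given $\cB_n$, the fiber $N_n$ of $\cU\cB_n \to \cU\cB$ is a summand of $\cU\cB_n$, hence $\kappa$--compact.
We may therefore choose $\cB_{n+1}$ such that $N_n \to \cU\cB_{n+1}$ is null.
Then $N_n \to N_{n+1}$ is null as well.
So $\colim_n N_n \simeq 0$, and $\cB_\infty := \colim_n \cB_n$ has the required properties.
\end{proof}

\begin{cor}\label{cor:small}\
\begin{enumerate}
 \item\label{it:small-realize} Let $\cB$ be $\kappa$--small, let $M$ be $\kappa$--compact and let $u \colon \cU\cB \to M$ be a map.
 Then there are a $\kappa$--small category $\cB'$, a functor $i \colon \cB \to \cB'$ and an equivalence $u' \colon \cU\cB' \to M$ with $u' \circ \cU i \simeq u$.
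 We can arrange that the composite of $i$ with some further functor is fully faithful.
 \item\label{it:small-motive} Every $\kappa$--compact motive is the motive of a $\kappa$--small category.
 \item\label{it:small-detect} A map of motives is an equivalence if it induces a bijection on $[\cU\cA,-]$ for all $\kappa$--small $\cA$.
\end{enumerate}
\end{cor}
\begin{proof}
For \eqref{it:small-realize}, combine \cref{cor:realize} with \cref{lem:shrink}.
The case $\cB = 0$ gives \eqref{it:small-motive}.
By \eqref{it:small-motive}, all shifts of the generators in \cref{lem:compact} are motives of $\kappa$--small categories, which proves \eqref{it:small-detect}.
\end{proof}

\begin{lem}\label{lem:count}
Suppose that $\lambda^{<\kappa} = \lambda$.
Up to equivalence, there are at most $\lambda$ many $\kappa$--small categories.
If $\cA$ is $\kappa$--small and $\cC$ is $\lambda^+$--small, then $[\cA,\cC]$ and $[\cU\cA,\cU\cC]$ have at most $\lambda$ elements.
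\end{lem}
\begin{proof}
We can model $\cA$ and $\cC$ by quasicategories with fewer than $\kappa$ and at most $\lambda$ simplices, respectively \cite[Proposition~5.4.1.2]{Lur09}.
This gives the bounds on the number of categories and functors.

By \cref{lem:compact}, every map $\cU\cA \to \cU\cC$ has the form $\cU F \circ w$ for a $\kappa$--small category $\cG$, a functor $F \colon \cG \to \cC$ and a map $w \colon \cU\cA \to \cU\cG$.
Apply \cref{cor:small}\eqref{it:small-realize} to $(w,\id) \colon \cU(\cA \times \cG) \to \cU\cG$.
We obtain $w \simeq (\cU j)^{-1} \circ \cU f$ for functors $f \colon \cA \to \cB'$ and $j \colon \cG \to \cB'$ with $\cB'$ $\kappa$--small.
There are at most $\lambda$ choices for $(\cG,\cB',F,f,j)$.
\end{proof}

\section{Separable functors and stable uniqueness}\label{sec:separable}

A functor $f \colon \cA \to \cB$ induces $f_! \colon \Ind(\cA) \to \Ind(\cB)$, whose right adjoint $f^*$ preserves colimits.
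Colimit-preserving endofunctors of $\Ind(\cA)$ are the same as biexact functors $\cA^\op \times \cA \to \Sp$.
Under this identification, the unit $\id \to f^*f_!$ corresponds to $\map_\cA(-,-) \to \map_\cB(f-,f-)$.

\begin{defn}
The functor $f$ is \emph{separable} if the unit $\id \to f^*f_!$ admits a retraction.
We denote by $\Sep(\cA,\cB) \subseteq \Map(\cA,\cB)$ the union of the components of separable functors.
\end{defn}

The terminology follows the one for ordinary categories \cite{Raf90}.
A \emph{continuous chain} is a diagram indexed by an ordinal whose value at each non-zero limit ordinal is the colimit of the preceding values.

\begin{lem}\label{lem:separable}\
\begin{enumerate}
 \item Fully faithful functors are separable.
 \item\label{it:sep-compose} If $f$ and $g$ are separable, so is $gf$. If $gf$ is separable, so is $f$.
 \item\label{it:sep-sum} If $f \colon \cA \to \cB$ is separable, so is $f \oplus f'$ for every functor $f' \colon \cA \to \cB$.
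 \item\label{it:sep-chain} Let $(\cC_\alpha)_\alpha$ be a continuous chain in which all functors $\cC_\alpha \to \cC_{\alpha+1}$ are separable.
 Then all transition functors and all functors $\cC_\alpha \to \colim_\beta \cC_\beta$ are separable.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion is clear.
The second follows by considering the composite $\map(-,-) \to \map(f-,f-) \to \map(gf-,gf-)$.
For the third, project $\map((f \oplus f')-,(f \oplus f')-)$ onto $\map(f-,f-)$.

For the last assertion, fix $\alpha$ and let $H_\beta$ be the restriction of $\map_{\cC_\beta}(-,-)$ to $\cC_\alpha^\op \times \cC_\alpha$, for $\beta \geq \alpha$.
Mapping spectra commute with filtered colimits of categories, so the $H_\beta$ form a continuous chain, and each map $H_\beta \to H_{\beta+1}$ has a retraction.
We obtain compatible retractions $H_\beta \to H_\alpha$ by transfinite induction, composing with these retractions at successor ordinals and passing to the colimit at limit ordinals.
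\end{proof}

Let $y \colon \cA \to \Ind(\cA)$ denote the Yoneda embedding.

\begin{lem}\label{lem:swindle}
Let $f,g \colon \cA \to \cB$ be separable.
Then there are exact functors $P \colon \cB \to \Ind(\cA)$ and $S \colon \cA \to \Ind(\cA)$ such that
\[ Pf \simeq S \simeq Pg \quad\text{and}\quad y \oplus S \simeq S. \]
\end{lem}
\begin{proof}
We work with colimit-preserving functors between the $\Ind$--completions and restrict to compact objects at the end.
Put
\[ Q := f^* \oplus g^*, \qquad T := Q \circ (f_! \oplus g_!), \qquad S := \bigoplus_{\bbN} \bigoplus_{n \geq 0} T^n, \qquad P := SQ. \]
Since $\id = T^0$ occurs infinitely often in $S$, we have $\id \oplus S \simeq S$.

By separability, $\id$ is a summand of $Qf_!$, which in turn is a summand of $T$.
Hence $S$ is a summand of $Pf_! = SQf_!$.
Conversely, $Pf_!$ is a summand of $ST$, and $ST$ is a summand of $S$.
Both $S$ and $Pf_!$ are equivalent to countable sums of copies of themselves.
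Now if $Y \simeq X \oplus X'$ and $Y \simeq \bigoplus_\bbN Y$, then
\[ Y \simeq \bigoplus_\bbN X \oplus \bigoplus_\bbN X' \simeq X \oplus Y. \]
Applying this in both directions gives $S \simeq S \oplus Pf_! \simeq Pf_!$.
The same argument applies to $g$.
\end{proof}

\begin{prop}\label{prop:hnn}
Let $f,g \colon \cA \to \cB$ be separable, and let $u \colon \cU\cB \to M$ be a map of motives with $u \circ \cU f \simeq u \circ \cU g$.
Then there are a separable functor $h \colon \cB \to \cZ$ and a map $u' \colon \cU\cZ \to M$ such that
\[ hf \simeq hg \quad\text{and}\quad u' \circ \cU h \simeq u. \]
\end{prop}
\begin{proof}
Choose $P$ and $S$ as in \cref{lem:swindle}.
Choose an uncountable regular cardinal $\mu$ such that $P$ takes values in the category $\overline{\cA} := \Ind(\cA)^\mu$ of $\mu$--compact objects.
This category has countable coproducts, so $\cU\overline{\cA} \simeq 0$.
Define $\cZ$ by the pushout square
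\[\begin{tikzcd}
 \cA \times \cA \ar[r, "y \times y"] \ar[d, "\varphi"'] & \overline{\cA} \times \overline{\cA} \ar[d, "k"] \\
 \cB \times \cA \ar[r, "j"] & \cZ
\end{tikzcd}
\qquad\qquad \varphi(a,a') := (fa \oplus ga',\, a \oplus a') \]
in $\catperf$, and define
\[ h(b) := j(b,0) \oplus k(Pb,Pb). \]
By \cref{thm:rsw}, the functor $j$ is fully faithful.
So the first summand of $h$ is fully faithful, and $h$ is separable by \cref{lem:separable}.

Next, we compare $hf$ and $hg$.
Put $W := k(S,S) \colon \cA \to \cZ$.
The square provides equivalences $k(y,0) \simeq j(f,\id)$ and $k(0,y) \simeq j(g,\id)$ of functors $\cA \to \cZ$.
Using $y \oplus S \simeq S$ in either variable of $k$, we obtain
\[ j(f,\id) \oplus W \simeq W \simeq j(g,\id) \oplus W. \]
Therefore,
\begin{align*}
 hf \simeq j(f,0) \oplus W &\simeq j(f,0) \oplus j(g,\id) \oplus W \simeq j(f \oplus g,\id) \oplus W \\
 &\simeq j(g,0) \oplus j(f,\id) \oplus W \simeq j(g,0) \oplus W \simeq hg.
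\end{align*}

It remains to construct $u'$.
The two horizontal functors in the square are fully faithful and have the same cofiber, so $\cU$ sends the square to a pushout.
Since $\cU\overline{\cA} \simeq 0$, the map $\cU j$ exhibits $\cU\cZ$ as the cofiber of
\[ \cU\varphi = \begin{pmatrix} \cU f & \cU g \\ \id & \id \end{pmatrix} \colon \cU\cA \oplus \cU\cA \to \cU\cB \oplus \cU\cA. \]
By assumption, the map $(u, -u \circ \cU f) \colon \cU\cB \oplus \cU\cA \to M$ becomes null after precomposition with $\cU\varphi$.
Hence it extends to a map $u' \colon \cU\cZ \to M$.
The second summand of $h$ factors through $\overline{\cA} \times \overline{\cA}$, so $\cU h \simeq \cU(j(-,0))$ and $u' \circ \cU h \simeq u$.
\end{proof}

\begin{proof}[Proof of \cref{thm:uniqueness}]
If $h$ is a motivic equivalence and $hf \simeq hg$, then $\cU f \simeq \cU g$.
Conversely, apply \cref{prop:hnn} to the identity of $\cU\cB$, and then \cref{cor:realize} to the resulting map $u' \colon \cU\cZ \to \cU\cB$.
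The composite $\cB \to \cZ \to \cB'$ is a separable motivic equivalence under which $f$ and $g$ become equivalent.
\end{proof}

\section{Purely infinite categories}\label{sec:hull}

We now iterate the constructions of the previous sections.
Recall that $\cC$ is $\kappa$--purely infinite if $\pi_0\Sep(\cA,\cC) \to [\cU\cA,\cU\cC]$ is bijective for all $\kappa$--small $\cA$.

\begin{defn}
Let $M$ be a motive.
A \emph{category over $M$} is a pair $(\cB,u)$ with $u \colon \cU\cB \to M$, that is, an object of $\catperf \times_{\mloc} (\mloc)_{/M}$.
\end{defn}

Since $\cU$ preserves filtered colimits, filtered colimits of categories over $M$ exist and are computed on underlying categories.

\begin{prop}\label{prop:chain}
Suppose that $\kappa \leq \lambda$ and $\lambda^{<\kappa} = \lambda$.
Let $M$ be the motive of a $\lambda^+$--small category, and let $(\cC_0,u_0)$ be a $\lambda$--small category over $M$.
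Then $(\cC_0,u_0)$ is the first term of a continuous chain $(\cC_\alpha,u_\alpha)_{\alpha < \lambda}$ of $\lambda$--small categories over $M$ and separable functors whose colimit $(\cC_\lambda,u_\lambda)$ has the following properties:
$u_\lambda$ is an equivalence, and $\cC_\lambda$ is $\kappa$--purely infinite.
\end{prop}
\begin{proof}
Let $(\cB,u)$ be a $\lambda$--small category over $M$.
A \emph{problem} at $(\cB,u)$ consists of a $\kappa$--small category $\cA$ and one of the following three kinds of data, taken up to homotopy.
In each case, we say when a separable functor $h \colon (\cB,u) \to (\cB',u')$ over $M$ \emph{solves} the problem.
\begin{itemize}
 \item[(E)] A map $v \colon \cU\cA \to M$.
 It is solved if there is a separable functor $f \colon \cA \to \cB'$ with $u' \circ \cU f \simeq v$.
 \item[(U)] Separable functors $f,g \colon \cA \to \cB$ with $u \circ \cU f \simeq u \circ \cU g$.
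 It is solved if $hf \simeq hg$.
 \item[(I)] A map $w \colon \cU\cA \to \cU\cB$ with $uw \simeq 0$.
 It is solved if $\cU h \circ w \simeq 0$.
\end{itemize}

Every problem has a solution with $\cB'$ $\lambda$--small.
For (E), take $(\cB \times \cA,(u,v))$.
For (U) and (I), \cref{prop:hnn} and \cref{cor:realize}, respectively, provide a solution $\cB \to \cZ$ of some size.
Write $\cZ$ as a $\lambda$--filtered colimit of $\lambda$--small categories $\cB_i$ under $\cB$.
Each $\cB_i$ is a category over $M$ by restriction, and $\cB \to \cB_i$ is separable by \cref{lem:separable}\eqref{it:sep-compose}.
Since $\cA$ and $\cU\cA$ are $\lambda$--compact, some $\cB_i$ already solves the problem.

Problems can be pushed forward along separable functors over $M$, and a solution remains a solution after composition with such a functor.
By \cref{lem:count}, there are at most $\lambda$ problems at $(\cB,u)$.

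Fix a surjection $\lambda \to \lambda \times \lambda$, $\beta \mapsto (\alpha(\beta),\gamma(\beta))$, such that $\alpha(\beta) \leq \beta$.
We construct the chain inductively, and enumerate the problems at each term by $\lambda$, with repetitions allowed, as soon as that term has been defined.
Let $\cC_\beta \to \cC_{\beta+1}$ solve the pushforward of the $\gamma(\beta)$--th problem at $\cC_{\alpha(\beta)}$.
At limit ordinals take the colimit, which is $\lambda$--small because $\lambda$ is regular.
By \cref{lem:separable}\eqref{it:sep-chain}, all transition functors and all functors $\cC_\alpha \to \cC_\lambda$ are separable.
Every problem at every term is solved at a later term.

Let $\cA$ be $\kappa$--small, and consider the maps
\[ \pi_0\Sep(\cA,\cC_\lambda) \to [\cU\cA,\cU\cC_\lambda] \xrightarrow{(u_\lambda)_*} [\cU\cA,M]. \]
The composite is surjective by (E).
Any two separable functors $\cA \to \cC_\lambda$ factor through some $\cC_\alpha$, and the factorizations are separable.
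So the composite is injective by (U).
By \cref{lem:compact}, every map $\cU\cA \to \cU\cC_\lambda$ factors through some $\cU\cC_\alpha$, so $(u_\lambda)_*$ is injective by (I).
Hence both maps are bijections.
Thus $\cC_\lambda$ is $\kappa$--purely infinite, and $u_\lambda$ is an equivalence by \cref{cor:small}\eqref{it:small-detect}.
\end{proof}

\begin{proof}[Proof of \cref{thm:hull}]
Choose a cardinal $\mu \geq \kappa$ such that $\cC$ is $\mu^+$--small, and put $\lambda := (2^\mu)^+$.
Then $\lambda$ is regular and $\lambda^\mu = \lambda \cdot (2^\mu)^\mu = \lambda$.
Apply \cref{prop:chain} to $M = \cU\cC$ and $(\cC_0,u_0) = (\cC,\id)$, and let $\widehat{\cC} := \cC_\lambda$.
The functor $\cC \to \widehat{\cC}$ is separable, and the induced map of motives is a section of the equivalence $u_\lambda$.
\end{proof}

By \cref{cor:small}\eqref{it:small-motive}, we can choose for each $n \in \bbZ$ an $\aleph_1$--small category $\cS^n$ with $\cU\cS^n \simeq \Sigma^n\unit$.
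Combining \cref{thm:hull} with the corepresentability of $K$--theory gives a description of all $K$--groups without relations.

\begin{cor}\label{cor:k-groups}
Let $\cC \to \widehat{\cC}$ be as in \cref{thm:hull}.
For every $n \in \bbZ$, the group $\pi_n\bfK(\cC)$ is isomorphic to the set of equivalence classes of separable functors $\cS^n \to \widehat{\cC}$, with addition given by direct sum. \qed
\end{cor}

\section{Functor categories and the plus construction}\label{sec:functors}

This section contains the proof of \cref{thm:functors}.
Throughout, $\cC$ is $\kappa$--purely infinite, $\cA$ is $\kappa$--small, and $\cF = \Funex(\cA,\cC)$.
Separable functors $\cA \to \cC$ exist by definition.
The first lemma sharpens Heller's criterion for equality in $K_0$, in that no cofiber sequences are needed.

\begin{lem}\label{lem:heller}
Let $e \in \cF$ be separable.
\begin{enumerate}
 \item\label{it:summand} Every object of $\cF$ is a direct summand of $e$.
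 \item\label{it:stable-iso} For $f,g \in \cF$, the conditions $f \oplus e \simeq g \oplus e$, $[f] = [g] \in K_0(\cF)$ and $\cU f \simeq \cU g$ are equivalent.
 \item\label{it:k0} The homomorphism \eqref{eq:comparison} is an isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
For $f \in \cF$, the functor $e \oplus f \oplus \Sigma f$ is separable by \cref{lem:separable}\eqref{it:sep-sum} and induces the same map of motives as $e$.
Hence it is equivalent to $e$.

In \eqref{it:stable-iso}, each condition implies the next.
If $\cU f \simeq \cU g$, then $f \oplus e$ and $g \oplus e$ are separable functors inducing the same map, so they are equivalent.

Every element of $K_0(\cF)$ is the class of an object, so \eqref{eq:comparison} is injective by \eqref{it:stable-iso}.
It is surjective by the definition of pure infiniteness.
\end{proof}

\begin{proof}[Proof of \cref{thm:functors}\eqref{it:internal-hom}]
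Write $H := \uHom(\cU\cA,\cU\cC)$, and let $\varepsilon \colon \cU\cF \to H$ be adjoint to the map induced by the evaluation functor $\cF \otimes \cA \to \cC$.
For $\kappa$--small $\cB$, consider the composite
\begin{equation}\label{eq:composite}
 K_0(\Funex(\cB,\cF)) \to [\cU\cB,\cU\cF] \xrightarrow{\varepsilon_*} [\cU\cB,H].
\end{equation}
By adjunction, this is the homomorphism \eqref{eq:comparison} for the $\kappa$--small category $\cB \otimes \cA$.
So it is bijective by \cref{lem:heller}\eqref{it:k0}, and $\varepsilon_*$ is surjective.
By \cref{cor:small}\eqref{it:small-detect}, it suffices to show that $\varepsilon_*$ is injective.

Let $w \colon \cU\cB \to \cU\cF$ satisfy $\varepsilon w \simeq 0$.
By \cref{lem:compact}, we can write $w \simeq \cU F \circ w_0$ for a $\kappa$--small category $\cG$, a functor $F \colon \cG \to \cF$ and a map $w_0 \colon \cU\cB \to \cU\cG$.
The motive $\cofib(w_0)$ is $\kappa$--compact.
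So \cref{cor:small}\eqref{it:small-realize} provides a functor $i \colon \cG \to \cG'$ to a $\kappa$--small category such that
\[ \cU\cB \xrightarrow{w_0} \cU\cG \xrightarrow{\cU i} \cU\cG' \]
is a cofiber sequence.
Since $\varepsilon \circ \cU F \circ w_0 \simeq 0$, there is a map $v \colon \cU\cG' \to H$ with $v \circ \cU i \simeq \varepsilon \circ \cU F$.

By the surjectivity of \eqref{eq:composite} for $\cG'$, we have $v \simeq \varepsilon \circ \cU F'$ for a functor $F' \colon \cG' \to \cF$.
By the injectivity of \eqref{eq:composite} for $\cG$, the functors $F'i$ and $F$ have the same class in $K_0(\Funex(\cG,\cF))$, and hence induce the same map of motives.
Therefore $w \simeq \cU F' \circ \cU i \circ w_0 \simeq 0$.
\end{proof}

The functor $\uHom(-,\cU\cC)$ turns colimits into limits.
So $K$--theory preserves many more limits than products, as long as they arise from a purely infinite category in the following way.

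\begin{cor}
On $\kappa$--small categories, the functors $\cU(\Funex(-,\cC))$ and $\bfK(\Funex(-,\cC))$ send exact sequences to fiber sequences and $\kappa$--small filtered colimits to limits. \qed
\end{cor}

For an $\mathbb{E}_\infty$--monoid $X$, we write $X^\gp$ for its group completion.
We use the group completion theorem \cite{MS76,RW13} in two forms.
First, $H_*(X^\gp) \cong H_*(X)[\pi_0(X)^{-1}]$.
Second, suppose that every element of $\pi_0X$ is a summand of a multiple of $e$.
Then the unit component of $X^\gp$ is the plus construction of $\colim_n X_{ne}$, where $X_{ne}$ is the component of $ne$.

\begin{proof}[Proof of \cref{thm:functors}\eqref{it:plus}]
We first show that the canonical map $(\cF^\simeq)^\gp \to \Omega^\infty\bfK(\cF)$ is an equivalence.
As $\cF$ is idempotent complete, we have $\Omega^\infty\bfK(\cF) \simeq \Omega|(S_\bullet\cF)^\simeq|$, where $S_\bullet$ is Waldhausen's construction.
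Put $G_n := ((S_n\cF)^\simeq)^\gp$.
For $n \geq 1$, let $r \colon S_n\cF \simeq \Fun([n-1],\cF) \to \cF^n$ take a filtered object to its graded pieces, and let $s$ be the section given by split filtrations.

Let $Y$ be a finite complex and let $x \colon Y \to (S_n\cF)^\simeq$ be a map, regarded as an object of $\Fun(Y,S_n\cF)$.
This object has a finite filtration whose graded pieces sum to $srx$.
Hence $x$ and $srx$ have the same class in $K_0(\Fun(Y,S_n\cF))$.
We have $\Fun(Y,S_n\cF) \simeq \Funex(\cA',\cC)$, where $\cA'$ is the tensor product of $\cA$ with the category freely generated by $Y \times [n-1]$.
Since $\cA'$ is $\kappa$--small, \cref{lem:heller}\eqref{it:stable-iso} shows that $x \oplus e' \simeq srx \oplus e'$ for some $e' \colon Y \to (S_n\cF)^\simeq$.
So $x$ and $srx$ become homotopic as maps to $G_n$.

Every homology class is supported on a finite complex.
Hence the ring endomorphism of $H_*(G_n)$ induced by $sr$ fixes the image of $H_*((S_n\cF)^\simeq)$, and so it is the identity by the group completion theorem.
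A map of grouplike $\mathbb{E}_\infty$--monoids which is an isomorphism on homology is an equivalence.
Thus $sr$ is an equivalence of $G_n$, and since $rs \simeq \id$, so is $r \colon G_n \to G_1^n$.

This is the Segal condition for $G_\bullet$, so $G_1 \simeq \Omega|G_\bullet|$.
Group completion commutes with geometric realization, and $|(S_\bullet\cF)^\simeq|$ is connected, hence already grouplike.
Therefore $|(S_\bullet\cF)^\simeq| \simeq |G_\bullet|$, and we obtain $(\cF^\simeq)^\gp = G_1 \simeq \Omega^\infty\bfK(\cF)$.

Together with part \eqref{it:internal-hom}, this shows that the composite
\[ \cF^\simeq \simeq \Map(\Sp^\omega,\cF) \xrightarrow{\cU} \Map(\unit,\cU\cF) \xrightarrow{\varepsilon_*} \Map(\cU\cA,\cU\cC) \]
is a group completion.
Since $\cU$ is symmetric monoidal, this composite is the map induced by $\cU$ on $\Map(\cA,\cC) = \cF^\simeq$.

Finally, let $e \in \cF$ be separable, with endomorphism ring spectrum $R$.
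By \cref{lem:heller}\eqref{it:summand}, every object of $\cF$ is a summand of $e$.
In particular, $e$ generates $\cF$, so $\cF \simeq \Perf(R)$.
The second form of the group completion theorem identifies the unit component of $(\cF^\simeq)^\gp$ with the plus construction of $BGL(R) = \colim_n B\Aut(e^{\oplus n})$.
\end{proof}

\begin{cor}\label{cor:pi1}
For every separable functor $f \colon \cA \to \cC$, the homomorphism $\pi_1(\Map(\cA,\cC),f) \to \pi_1(\Map(\cU\cA,\cU\cC),\cU f)$ is surjective.
\end{cor}
\begin{proof}
By \cref{thm:functors}\eqref{it:plus}, every element of the target is, up to translation, the class of an automorphism $a$ of some $e^{\oplus n}$.
By \cref{lem:heller}\eqref{it:summand}, we have $f \simeq e^{\oplus n} \oplus f'$ for some $f'$.
The automorphism $a \oplus \id_{f'}$ is the required preimage.
\end{proof}

\section{Classification}\label{sec:classification}

A \emph{separable $\kappa$--filtration} of $\cC$ is a continuous chain $(\cC_\alpha)_{\alpha < \kappa}$ of $\kappa$--small categories and separable functors with colimit $\cC$.
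So a $\kappa$--Kirchberg category is a $\kappa$--purely infinite category which admits such a filtration.
Before classifying these categories, we show that they are singled out by a single extension property.

\begin{prop}\label{prop:extension}
Suppose that $\cC$ has a separable $\kappa$--filtration.
Then the following are equivalent:
\begin{enumerate}
 \item\label{it:ext-pi} $\cC$ is $\kappa$--purely infinite.
 \item\label{it:ext-ep} For every separable motivic equivalence $h \colon \cA \to \cB$ of $\kappa$--small categories and every separable functor $f \colon \cA \to \cC$, there is a separable functor $F \colon \cB \to \cC$ with $Fh \simeq f$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume \eqref{it:ext-pi}, and choose a separable functor $F$ inducing $\cU f \circ (\cU h)^{-1}$.
Then $Fh$ and $f$ are separable and induce the same map of motives, so they are equivalent.

Now assume \eqref{it:ext-ep}, and let $\cA$ be $\kappa$--small.
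Denote the separable functors $\cC_\alpha \to \cC$ by $\iota_\alpha$.
Every map $v \colon \cU\cA \to \cU\cC$ has the form $\cU\iota_\alpha \circ w$.
Apply \cref{cor:small}\eqref{it:small-realize} to $(w,\id) \colon \cU(\cA \times \cC_\alpha) \to \cU\cC_\alpha$.
We obtain a $\kappa$--small category $\cB$ and functors $f \colon \cA \to \cB$ and $h \colon \cC_\alpha \to \cB$ such that $\cU h$ is an equivalence and $\cU h \circ w \simeq \cU f$.
Both functors are separable by \cref{lem:separable}\eqref{it:sep-compose}.
If $F$ is a separable extension of $\iota_\alpha$ along $h$, then $Ff$ is a separable functor inducing $v$.

Let $f,g \colon \cA \to \cC$ be separable with $\cU f \simeq \cU g$.
For large $\alpha$, they lift to separable functors $f_\alpha,g_\alpha \colon \cA \to \cC_\alpha$ with $\cU f_\alpha \simeq \cU g_\alpha$.
By \cref{thm:uniqueness}, there is a separable motivic equivalence $h \colon \cC_\alpha \to \cB$ with $hf_\alpha \simeq hg_\alpha$.
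The latter equivalence already holds in some $\kappa$--small category through which $h$ factors.
By \cref{lem:shrink}, we may therefore assume that $\cB$ is $\kappa$--small.
Extending $\iota_\alpha$ along $h$ shows that $f \simeq g$.
\end{proof}

\begin{lem}\label{lem:connected}
Let $(\cA,v)$ and $(\cC,u)$ be categories over $M$.
Suppose that $\cA$ is $\kappa$--small, $\cC$ is $\kappa$--purely infinite and $u$ is an equivalence.
Then the space of separable functors $(\cA,v) \to (\cC,u)$ over $M$ is non-empty and connected.
\end{lem}
\begin{proof}
This space is the fiber of $\Sep(\cA,\cC) \to \Map(\cU\cA,\cU\cC) \simeq \Map(\cU\cA,M)$ over $v$.
That map is bijective on $\pi_0$ by assumption, and it is surjective on $\pi_1$ at every base point by \cref{cor:pi1}.
\end{proof}

\begin{proof}[Proof of \cref{thm:classification}]
For \eqref{it:class-unique}, put $M := \cU\cD$.
Regard $\cD$ as a category over $M$ via the identity, and $\cC$ via the given equivalence.
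It suffices to construct an equivalence $\cC \simeq \cD$ over $M$.
Choose separable $\kappa$--filtrations with $\cC_0 = 0 = \cD_0$.
Their terms are categories over $M$ by restriction, and all functors and homotopies below are taken over $M$.
Since filtered colimits of spaces commute with fibers, a $\kappa$--small category over $M$ is $\kappa$--compact among categories over $M$.

We claim that for every equivalence $\theta \colon \cC_a \to \cD_b$, there are ordinals $a < a' < \kappa$ and $b < b' < \kappa$ and a commutative square
\[\begin{tikzcd}
 \cC_a \ar[r] \ar[d, "\theta"'] & \cC_{a'} \ar[d, "\theta'"] \\
 \cD_b \ar[r] & \cD_{b'}
\end{tikzcd}\]
in which $\theta'$ is an equivalence and the horizontal functors are the transition functors.
To see this, we construct increasing sequences $a = a_0 < a_1 < \dots$ and $b = b_0 < b_1 < \dots$ and separable functors
\begin{equation}\label{eq:zigzag}
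 \cC_{a_0} \xrightarrow{\varphi_0 = \theta} \cD_{b_0} \xrightarrow{\psi_0} \cC_{a_1} \xrightarrow{\varphi_1} \cD_{b_1} \xrightarrow{\psi_1} \cC_{a_2} \to \dots
\end{equation}
such that the composite of any two consecutive functors is equivalent to a transition functor.

Suppose that $\varphi_n$ has been defined.
By \cref{lem:connected}, there is a separable functor $\psi \colon \cD_{b_n} \to \cC$.
By the same lemma, the separable functor $\psi\varphi_n$ is equivalent to the structure functor $\cC_{a_n} \to \cC$.
By compactness, $\psi$ and this equivalence lift to $\cC_{a_{n+1}}$ for some $a_{n+1} > a_n$.
The lift $\psi_n$ is separable by \cref{lem:separable}\eqref{it:sep-compose}.
The functor $\varphi_{n+1}$ is obtained from $\psi_n$ in the same way.

Put $a' := \sup_n a_n$ and $b' := \sup_n b_n$.
A sequential diagram is determined by its consecutive maps.
By continuity of the filtrations, the colimit of \eqref{eq:zigzag} is therefore equivalent to $\cC_{a'}$ under $\cC_a$, and also to $\cD_{b'}$ under $\cD_b$.
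This proves the claim.

Now start with $\cC_0 = \cD_0$, apply the claim at successor ordinals, and pass to colimits at limit ordinals.
This produces strictly increasing continuous sequences $(a(i))_{i < \kappa}$ and $(b(i))_{i < \kappa}$ in $\kappa$ and an equivalence of chains $(\cC_{a(i)})_i \simeq (\cD_{b(i)})_i$.
Both sequences are cofinal in $\kappa$, so the colimit is an equivalence $\cC \simeq \cD$ over $M$.

For \eqref{it:class-exist}, note that a $\kappa$--Kirchberg category is $\kappa^+$--small, so its motive is $\kappa^+$--compact by \cref{lem:compact}.
The resulting map on equivalence classes is injective by \eqref{it:class-unique}.
Every $\kappa^+$--compact motive $M$ is the motive of a $\kappa^+$--small category by \cref{cor:small}\eqref{it:small-motive}.
Applying \cref{prop:chain} with $\lambda = \kappa$ and $\cC_0 = 0$ gives a $\kappa$--Kirchberg category with motive $M$.
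\end{proof}

\begin{rem}\label{rem:uncountable}
A $\kappa$--purely infinite category $\cC$ is never countable.
Indeed, for every finitely generated group $G$ there is a separable functor $\Perf(\bbZ[G]) \to \cC$, so $G$ embeds into an automorphism group in the homotopy category of $\cC$.
There are uncountably many finitely generated groups, and only countably many of them can occur in a countable category.
We do not know whether, without the continuum hypothesis, there is an analog of \cref{thm:classification} for $\aleph_1$--purely infinite categories of cardinality $2^{\aleph_0}$.
\end{rem}

\end{document}
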